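\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\bx}{\mathbf x}
\newcommand{\bm}{\mathbf m}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\re}{\operatorname{Re}}

\title{On complete hyperk\"ahler four-manifolds of infinite topological type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the complete hyperk\"ahler four-manifolds with infinite second Betti number, assuming nothing about curvature, volume growth or symmetry. Each is a Gibbons--Hawking space or a member of a dihedral family, which is described by one electrostatic equation for an ellipse in $\R^3$. We determine the parameters of this family exactly. With the known results for finite Betti number, this completes the list of simply connected complete anti-self-dual gradient steady Ricci solitons.
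\end{abstract}

\section{Introduction.}

A gradient steady Ricci soliton is a complete Riemannian manifold with $Ric+\nabla\nabla f=0$ for some function $f$. X.~Chen and Y.~Wang \cite{CW} proved that a four-dimensional one with $W^+=0$ is the Bryant soliton or is Ricci flat. They left the Ricci flat case open, and pointed to examples of infinite topological type. In that case the universal cover is hyperk\"ahler. So what remains is to classify complete hyperk\"ahler four-manifolds $(X,g,\omega_1,\omega_2,\omega_3)$.

Much is known when the energy $\int|Rm|^2$ is finite. Kronheimer \cite{Kr} classified the ALE spaces, and Minerbe \cite{Mi} and G.~Chen--X.~Chen \cite{CC} the ALF spaces. Sun and Zhang \cite{SZ} proved that every noncompact nonflat example of finite energy is ALE, ALF, ALG, ALG$^*$, ALH or ALH$^*$; in particular it has finite topological type. Recently Ozuch \cite{Oz} showed that $b_2<\infty$ already implies finite energy.

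For $b_2=\infty$ there are examples. Let $c\ge0$ and let $S\subset\R^3$ satisfy $\sum_{p\in S}(1+|p|)^{-1}<\infty$. The Gibbons--Hawking metric
\[
V\,d\mu^2+V^{-1}\theta^2,\qquad V=c+\sum_{p\in S}\frac1{2|\mu-p|},\qquad d\theta=*dV,
\]
defines a complete hyperk\"ahler manifold $A(c,S)$. For infinite $S$ this goes back to Anderson, Kronheimer and LeBrun \cite{AKL}. Goto \cite{Go} constructed examples of type $D_\infty$. In this range curvature can be unbounded and asymptotic cones need not be unique \cite{Ha}.

We prove that there are exactly two families. To describe the second, identify $p\in\R^3$ with the quadratic polynomial
\[
p(\zeta)=(p_2+ip_3)+2p_1\zeta-(p_2-ip_3)\zeta^2 .
\]
A real symmetric $3\times3$ matrix $M$ gives a \emph{real quartic} $z=\sum M_{ab}e_a(\zeta)e_b(\zeta)$. The identity gives $0$, so real quartics form a space $\R^5$, and each $z$ comes from a unique matrix $M_z$ with eigenvalues $a^2\ge b^2\ge 0$ and $0$. Let $\cE_z\subset\R^3$ be the corresponding flat elliptical disc, with semi-axes $a,b$. It degenerates exactly on the cone of squares $Q=\{p^2:p\in\R^3\}$. Put
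\begin{equation}\label{U}
U_z(p)=\frac12\int_\lambda^\infty\frac{ds}{\sqrt{\det(M_z+s)}},\qquad K(z)=U_z(0),
\end{equation}
where $-\lambda\le0$ is the lowest eigenvalue of $M_z-pp^t$. This is the classical potential of a unit charge on the conductor $\cE_z$, and $1/K(z)$ is the capacity of $\cE_z$.

Call $(c,\bx)$ \emph{admissible} if $c\ge0$ and $\bx=(x_i)$ is a sequence of at least three points of $\R^3$ with
\[
x_i\neq\pm x_j\quad(i\ne j),\qquad \sum_i(1+|x_i|)^{-1}<\infty .
\]
Define
\begin{equation}\label{Sigma}
\Sigma(c,\bx)=\Big\{z\in\R^5\setminus Q:\ c+\sum_iU_z(x_i)=2K(z),\ \text{no nonzero $x_i$ lies on }\cE_z\Big\}.
\end{equation}
Let $I_\zeta$, $\zeta\in\PP$, be the complex structures of $X$, with holomorphic symplectic forms $\Omega(\zeta)=\sum\omega_ae_a(\zeta)$. We say that $X$ is \emph{of type $D(c,\bx)$} if there is a proper map $z:X\to\R^5$ such that:
\begin{itemize}
\item $z(\zeta)$ is $I_\zeta$-holomorphic for every $\zeta$;
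\item the Hamiltonian flow of $\sqrt{z(\zeta)}$ for $\Omega(\zeta)$ has least period $2\pi$;
\item $z$ restricts to a covering map from an open subset of $X$ onto $\Sigma(c,\bx)$.
\end{itemize}
The metric can be read off from this hypersurface; see Lemma \ref{hyp} and Section 5. Here are the main results.

\begin{thm}\label{main}
A complete connected hyperk\"ahler four-manifold with $b_2=\infty$ is simply connected, and it is one of the following:
\begin{enumerate}
\item $A(c,S)$, with $S$ infinite.
\item A manifold of type $D(c,\bx)$, with $(c,\bx)$ admissible and $\bx$ infinite.
\end{enumerate}
\end{thm}

\begin{thm}\label{moduli}
For every admissible $(c,\bx)$ with $\bx$ infinite there is exactly one simply connected complete manifold of type $D(c,\bx)$, up to triholomorphic isometry. It has $b_2=\infty$, and it determines $c$ and the set $\{\pm x_i\}$.
\end{thm}

Combining these with \cite{CW,Oz,SZ} gives the following.

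\begin{cor}
A simply connected complete four-dimensional gradient steady Ricci soliton with $W^+=0$ is the Bryant soliton, $\R^4$, a K3 surface, a gravitational instanton of one of the six types above, some $A(c,S)$, or some $D(c,\bx)$.
\end{cor}

\begin{rmk}
Several ideas come from the finite energy theory. Short geodesic loops are used in \cite{Mi,CC}, and flat structures on three-dimensional limits in \cite{SZ}. For ALF-$D_k$ spaces the quartic $z$ was obtained in \cite{CC}, and Cherkis and Hitchin \cite{CH} described their twistor lines by Abel's theorem. The link between the curve $\eta^2=z(\zeta)$ and an ellipse appears in Hurtubise \cite{Hu}. Our difficulty is that there is no model at infinity and no compactification. We replace them by potential theory on $X$: the equation in \eqref{Sigma} turns out to be the Riesz decomposition of the superharmonic function $K\circ z$. The two theorems do not use \cite{Oz}.
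\end{rmk}

\section{Proof of Theorem \ref{main}: the asymptotic cones.}

We freely use the Li--Yau, Cheng--Yau and weak Harnack inequalities, on $X$ and on its limit spaces, and the basic theory of those limits \cite{ChC}. A set is \emph{polar} if a superharmonic function is infinite on it. Closed polar sets do not disconnect, and they are removable for bounded harmonic and for nonnegative superharmonic functions.

Let $H_t$ be the heat kernel of $X$, put $h_t(x)=H_t(x,x)$, and define
\[
m_T=\int_0^T\big(h_t-(4\pi t)^{-2}\big)\,dt .
\]
This is smooth because $Ric=0$, and nonnegative by the Cheeger--Yau comparison. The first lemma is a form of the local index theorem.

\begin{lem}\label{mass}
There is $c_0>0$ with $\Delta m_T\le2h_T-c_0|Rm|^2$. If $X$ is parabolic, it has finite energy.
\end{lem}
\begin{proof}
The spin bundle $S^+$ is flat and trivial of rank two. Let $H_t^-$ be the heat kernel of $S^-$. From $\partial_te^{-tD^2}=-De^{-tD^2}D$ we get, on the diagonal,
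$\partial_t\operatorname{tr}H^-_t=-2\sum\nabla^x_i\nabla^y_iH_t$. Hence
\[
\partial_t(2h_t-\operatorname{tr}H_t^-)=\Delta h_t .
\]
As $t\to0$ the bracket tends to the $\hat A$-density $c_0|Rm|^2$. Integrating in $t$ gives the inequality.

Since $m_T\ge0$, Duhamel's formula on an exhaustion gives, for fixed $o$ and $T>1$,
\[
c_0\int_0^T\!\!\int H_t(o,\cdot)|Rm|^2\le m_T(o)+2\int_0^T\!\!\int H_t(o,\cdot)h_T\le C(o)+C\int_1^T\frac{dt}{|B(o,\sqrt t)|}.
\]
If $X$ is parabolic, the last integral diverges. Divide by it and use the lower heat kernel bound.
\end{proof}

Euclidean volume growth also implies finite energy \cite{ChN}. So until the proof of Theorem \ref{main} at the end of Section 4 we assume:
\begin{equation}\label{star}
X\text{ is simply connected and nonparabolic, and }|B(o,r)|=o(r^4).
\end{equation}

\begin{lem}\label{iso}
If $A\in H_2(X;\Z)$ and $A\cdot A=0$, then $\int_A\omega_a=0$ for all $a$.
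\end{lem}
\begin{proof}
Let $\tau$ be a compactly supported Poincar\'e dual of $A$, with $\tau^+=\sum\tau_a\omega_a$. Let $u_a$ be the Green potential of $2\tau_a$, and $\alpha=d^*\sum u_a\omega_a$. Then $d^+\alpha=\tau^+$ and $\alpha\in L^2$, and Bochner's formula gives $d\alpha\in L^2$. The form $\tau-d\alpha$ is anti-self-dual, so a cutoff argument gives $\|\tau-d\alpha\|^2=-A\cdot A=0$.

Thus outside the support of $\tau$, the form $\alpha$ is closed with integer periods, and it is the differential of a map $\theta$ to $\R/\Z$. At distance $r$ from $o$,
\[
|\alpha|\le C\int_r^\infty\frac{ds}{|B(o,s)|}.
\]
This bound is decreasing, and it is integrable in $r$ by nonparabolicity. Each point outside $B(o,R)$ is joined radially to $\partial B(o,R)$, which is covered by a bounded number of balls of radius $R/2$. So for large $R$ the map $\theta$ omits a value outside $B(o,R)$, and $\alpha$ is exact there. Hence $\tau$ has a compactly supported primitive.
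\end{proof}

\begin{prop}\label{cones}
Let $(Y,\nu)$ be a collapsed pointed limit of rescalings $X_j$ of $X$, with arbitrary base points and renormalized measures. There are a homeomorphism $\mu:Y\to\R^3/\Gamma$, with $\Gamma=\{1\}$ or $\{\pm1\}$, and a function $v>0$ with the following properties.
\begin{enumerate}
\item Harmonic functions on open subsets of $Y$ are exactly the Euclidean harmonic functions of $\mu$.
\item If harmonic functions $f_j,h_j$ converge to $f,h$, then weakly
\begin{equation}\label{br}
\langle\nabla f_j,\nabla h_j\rangle\to v^{-1}\partial f\cdot\partial h,\qquad
\omega_a(\nabla f_j,\nabla h_j)\to v^{-1}(\partial f\times\partial h)_a ,
\end{equation}
where $\partial$ is the Euclidean gradient.
\item Put $\varphi(r)=\nu(B(y,r))/r^2$. After scaling $\nu$, each $B(y,r)$ lies between the Euclidean balls about $\mu(y)$ of radii $C^{-1}\varphi(r)$ and $C\varphi(r)$. Moreover $\varphi(Lr)\ge C^{-1}L\varphi(r)$ for $L\ge1$. Here $C$ is universal.
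\end{enumerate}
\end{prop}

By (2), a linear relation among the vectors $\nabla f_j$ and $I_a\nabla f_j$, for finitely many such sequences, holds asymptotically in $L^2$ if and only if it holds for the limits, viewed as invariant functions on flat $\R^3\times S^1$.

\begin{proof}
By \cite{CN}, almost every tangent cone of $Y$ is $\R^k$ for a single $k\le3$. Tangent cones are again limits of rescalings of $X$.

\emph{Step 1: $k\ne2$.} Suppose $X_j\to\R^2$, and take harmonic splitting maps $u=(u_1,u_2)$. A regular fibre $A$ is compact, with $A\cdot A=0$. For a bump function $\chi$ of integral one,
\[
\int_A\omega_a=\int\chi(u)\,\omega_a(\nabla u_1,\nabla u_2).
\]
By the Hessian estimate and the Poincar\'e inequality, $(\omega_a(\nabla u_1,\nabla u_2))_a$ is close in mean to a constant unit vector. This contradicts Lemma \ref{iso}.

In Steps 2--6 we assume $k=3$.

\emph{Step 2: action coordinates.} Put $\ell=2\,\mathrm{inj}$. Call $x$ \emph{$\epsilon$-thin} if $B(x,\ell(x)/\epsilon)$, scaled by $1/\ell(x)$, is $\epsilon$-close in $C^{10}$ to a ball in $\R^3\times\R/\Z$. For a small fixed $\epsilon$, a thin point has a shortest geodesic loop $\gamma_x$, unique up to orientation and smooth in $x$. Integrating $\omega_a$ over these loops gives a closed $\R^3$-valued one-form $\beta$, defined up to sign. It is close to $(\ell\,\iota_e\omega_a)_a$, where $e$ is the unit tangent of $\gamma_x$. Since $H_2(B^3\times S^1)=0$, it is exact in each model neighbourhood. So the leaves of $\ker\beta$ are circles, and the leaves through thin points form a circle bundle $\mathcal U$ over a three-manifold.

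On the double cover of $\mathcal U$ that orients the circles, the periods of $\beta$ are periods of $\omega$ on tori lying over loops in the base. These tori have self-intersection zero, so the periods vanish by Lemma \ref{iso}. Hence each component of $\mathcal U$ carries a map to $\R^3/\pm1$ with differential $\beta$.

\emph{Step 3: most geodesics are thin.} Call $x$ \emph{$(\epsilon,r_0)$-good} if for every $r\le r_0$ the ball $B(x,r)$ is $\epsilon r$-close to a ball in some $\R^3\times S^1$, where the circle has length in $[0,\infty]$. Given $\epsilon$ and $\delta$, for small $r_0$ and large $j$ all but a measure $\delta$ of a fixed ball in $X_j$ is good. Indeed, cover most of $Y$ by balls close to $\R^3$. By the maximal inequality, their splitting maps remain splitting at all smaller scales about most points; compare \cite{KW}. A limit $\R^3\times N$ with $N$ not a point is noncollapsed, so it is smooth by \cite{ChN}.

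The H\"older continuity theorem of Colding and Naber \cite[Theorem 1.1]{CN} says that along a minimizing geodesic, a definite distance from its ends,
\[
d_{GH}\big(B(\gamma(s),r),B(\gamma(t),r)\big)\le Cr|s-t|^\alpha\qquad\text{for all small }r.
\]
By volume comparison, the segments between most pairs extend a definite amount at both ends. By the segment inequality, most of them have an almost dense set of good points. So most segments consist entirely of good points, with a slightly worse $\epsilon$.

At a good point, descend from $r_0$ to the first scale at which the ball is not $\delta$-close to $\R^3$, where $\epsilon\ll\delta$. The ball is noncollapsed at that scale, so it is smoothly close to its model, and the point is thin. At larger scales up to a fixed fraction of $r_0$, doubling the radius multiplies the volume by at least $2^{5/2}$. Therefore the times $t\ge L^2\ell^2$ contribute at most $(CL^{-1/2}+o(1))\ell^{-2}$ to $m_1$. The remaining times are computed in the flat model, where $\sum_{n\ne0}(4\pi^2n^2)^{-1}=1/12$.

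A diagonal argument now gives sets $U_j\subset X_j$ of $o(1)$-thin points such that $12\ell^2m_1\to1$ uniformly on $U_j$, and such that all but a measure $o(1)$ of the pairs in any fixed ball are joined by segments in $U_j$.

\emph{Step 4: the limit map.} Let $\bar m_j$ be the mean of $m_1$ on the unit ball $B_1\subset X_j$, and put $v_j=m_1/\bar m_j$. Step 3 gives $\bar m_j|B_1|\to\infty$. So Lemma \ref{mass} gives $\Delta v_j\le o(1)$. By the weak Harnack and Caccioppoli inequalities, the $v_j$ are locally bounded below, and a subsequence converges in $L^1_{loc}$ to a function $v$ with
\begin{equation}\label{A1}
v^{1/4}\in H^1_{loc},\qquad \frac1{\nu(B)}\int_Bv\,d\nu\le C\inf_Bv\quad\text{for every ball }B .
\end{equation}
One component of $\mathcal U$ contains most points. Multiply its map by $\sqrt{12\bar m_j}$ to get $\mu_j$. On $U_j$,
\[
d\mu_{j,a}=\pm v_j^{-1/2}\big(\iota_e\omega_a+o(1)\big).
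\]
If the typical values of $\mu_j$ diverge, choose a branch and translate it. Integrating along the segments of Step 3, we see that a subsequence converges in measure to a map $\mu:Y\to\R^3/\pm1$. It is Lipschitz on each ball $B$, with constant $C(\inf_Bv)^{-1/2}$.

Blow up slowly at a regular point $y$ that is a Lebesgue point of $v$, and take splitting maps $u=(u_1,u_2,u_3)$. At points of $U_j$ we have $du(e)=o(1)$, because Lipschitz harmonic functions on $\R^3\times S^1$ are invariant. Along most segments $\int|\Hess u|=o(1)$. So along them $\iota_e\omega=\pm O\,du+o(1)$, with a constant sign and a fixed orthogonal matrix $O$. Thus the blow-up of $\mu$ is $v(y)^{-1/2}O$. It follows that $\mu\ne0$ almost everywhere, and that local branches satisfy
\[
\langle\nabla\mu_a,\nabla\mu_b\rangle=v^{-1}\delta_{ab}.
\]

Define $\partial_a$ by $df=\sum\partial_af\,d\mu_a$, and put $dx=v^{-1}d\nu$. The same blow-up proves \eqref{br} for any uniformly Lipschitz sequences converging strongly in $H^1$. Every Lipschitz function has such an approximation, and convergent sequences of harmonic functions are of this kind \cite{AH}. Since $\omega_a$ is closed, we obtain on $\{\mu\ne0\}$
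\begin{equation}\label{comm}
\int(\partial_af\,\partial_bh-\partial_bf\,\partial_ah)\,dx=0
\end{equation}
whenever $f$ has small compact support. Taking $h=\mu_b$ gives $\int\partial_af\,dx=0$. So $\mu_a$ is harmonic, and so is every Euclidean harmonic function of $\mu$. In particular $1/|\mu|$ is a nonconstant positive superharmonic function. Hence $Y$ is nonparabolic, and $\mu^{-1}(0)$ is polar. This set is nonempty, by Liouville's theorem.

\emph{Step 5: derivatives of harmonic functions are harmonic.} Let $u$ be harmonic on an open subset of $\{\mu\neq0\}$, and put $w_a=\partial_au=v\langle\nabla u,\nabla\mu_a\rangle$. We use the second order calculus of \cite{Gi}. Differentiating $\langle\nabla\mu_a,\nabla\mu_b\rangle=v^{-1}\delta_{ab}$ gives $|\Hess\mu_a|\le Cv^{-3/2}|\nabla v|$. So locally
\[
|\nabla w_a|\le C\big(|\nabla v^{1/2}|+v^{1/2}|\Hess u|\big)\in L^1 ,
\]
as one sees by truncating $v$ and using \eqref{A1}. Thus \eqref{comm} applies with $h=w_a$. Integration by parts gives $\partial_aw_b=\partial_bw_a$ and $\sum\partial_bw_b=0$. For Lipschitz test functions $f$, then,
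\[
\int\sum_b\partial_bf\,\partial_bw_a\,dx=\int\sum_b\partial_bf\,\partial_aw_b\,dx=\int\partial_af\sum_b\partial_bw_b\,dx=0 .
\]
Taking for $f$ a cutoff times a Green potential shows, as in Weyl's lemma, that $w_a$ is harmonic.

\emph{Step 6: the homeomorphism.} Fix $y_0\in\mu^{-1}(0)$ and let $G=G(\cdot,y_0)$ be the Green function. By Step 5, the functions
\[
L_{ab}G=\mu_a\partial_bG-\mu_b\partial_aG,\qquad EG=\sum\mu_a\partial_aG
\]
are single-valued and harmonic on $\{\mu\ne0\}$. Apply the mean value inequality on a ball whose radius is half the distance to $\mu^{-1}(0)$. By \eqref{A1} and the Lipschitz bound on $\mu$, these functions are $O(G)$. By the Riesz decomposition they are constant multiples of $G$. The cyclic identity $\sum\mu_cL_{ab}=0$ then forces $L_{ab}G=0$. So $G$ is a multiple of a power of $|\mu|$, and the power must be $-1$. Hence $\mu$ is proper and vanishes only at $y_0$.

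Let $D$ be a Euclidean ball avoiding $0$, and let $w$ be harmonic on $\mu^{-1}(D)$. Step 5 and the Caccioppoli inequality with cutoffs $\chi(\mu)$ give the Cauchy estimates for $\partial^\alpha w$ in $L^2(dx)$. They hold locally uniformly too, by the mean value inequality and \eqref{A1}. So for $q$ and $\mu(y)$ in a smaller concentric ball $D'$, the series $\sum\partial^\alpha w(y)(q-\mu(y))^\alpha/\alpha!$ converges. Its differential in $y$ vanishes. Therefore, on each component $N$ of $\mu^{-1}(D')$, the function $w$ is a Euclidean harmonic function of $\mu$. In particular unique continuation holds.

Suppose $x,x'\in N$ have the same image. Then $G(x,y)=G(x',y)$ whenever $\mu(y)\notin D$. By unique continuation this holds off the polar set $\mu^{-1}(\mu(x))$, and so $x=x'$. Also $\mu(N)=D'$, since otherwise $1/|\mu-q|$ would have an interior maximum on $N$ for a suitable $q$. So $\mu$ is a connected covering of $(\R^3\setminus0)/\pm1$. If it has degree two, we lift it to $\R^3$. This proves (1) and (2).

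The fields $\partial_a$ preserve $dx$, so we may scale $\nu$ to make $dx$ Lebesgue measure. Then the Green function of $Y$ is the Euclidean one. By the Li--Yau bounds, $B=B(y,r)$ lies between Euclidean balls with radii comparable to some $\delta\le C\varphi(r)$. By \eqref{A1}, $\delta^3\asymp\nu(B)/\inf_Bv$. The Lipschitz bound gives $\delta\le Cr(\inf_Bv)^{-1/2}$. Together these yield
\[
\delta\asymp\varphi(r)\asymp r(\inf\nolimits_Bv)^{-1/2},
\]
which proves (3).

\emph{Step 7: $k\ne1$.} Suppose $X_j\to\R$. Descend to the first scale at which the pointed distance to $\R$ equals a small fixed $\epsilon$. The new limit has two ends, so it is $\R\times N$ with $N$ compact and not a point. Its dimension is neither $2$ nor $3$, by what we have proved. So it is noncollapsed, hence smooth, and $N$ is a flat three-torus. The convergence is then smooth, and a two-torus in $N$ contradicts Lemma \ref{iso}.
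\end{proof}

\section{Proof of Theorem \ref{main}: the quartic.}

A \emph{multiplet} is a polynomial $z(\zeta)$, whose coefficients are functions on $X$, that is $I_\zeta$-holomorphic for every $\zeta$. Its coefficients are harmonic. A real quadratic multiplet is the moment map of a triholomorphic Killing field. We quote:

\begin{thm}[Bielawski \cite{Bi}, Swann \cite{Sw}]\label{BS}
A complete connected hyperk\"ahler four-manifold with a nontrivial tri-Hamiltonian circle action is some $A(c,S)$.
\end{thm}

Put $\varphi(r)=|B(o,r)|/r^2$. By Proposition \ref{cones}(3), $\varphi(Lr)\ge2\varphi(r)$ for a fixed $L$ and all large $r$. In particular $G(o,\cdot)\asymp1/\varphi$ at infinity. Let $\cH_d$ be the space of harmonic functions that vanish at $o$ and are $O(\varphi^{d+1/2})$.

\begin{lem}\label{mult}
We have $\dim\cH_1\le3$ and $\dim\cH_2\le8$. Suppose $X$ is not of the form $A(c,S)$. Then every asymptotic cone is $\R^3/\pm1$, based at the vertex, and $X$ has a real quartic multiplet $z$ whose normalized blow-downs are positive multiples of $\mu^2$. Every real quartic multiplet that is $O(\varphi^{5/2})$ has the form $\lambda z+z_0$, with $\lambda\in\R$ and $z_0\in\R^5$.
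\end{lem}
\begin{proof}
We use a three circles argument, as in \cite{Di}. Fix a large $\Lambda$, choose $R_k$ with $\varphi(R_k)=\Lambda^k$, and let $N_k$ be the supremum norm on $B(o,R_k)$. Let $d\in\{1,2\}$ and $s\in\{d+\frac12,d+\frac34\}$. For harmonic $u$ on $B(o,R_{k+1})$ with $u(o)=0$, and all $k\ge k_0$,
\begin{equation}\label{three}
N_{k+1}(u)\le\Lambda^sN_k(u)\quad\Longrightarrow\quad N_k(u)\le\Lambda^sN_{k-1}(u).
\end{equation}
Otherwise pass to a limit with $N_k=1$, and apply Proposition \ref{cones}. The terms of degree greater than $d$ in the Euclidean expansion of the limit are $O(\Lambda^{s-d-1})$ on the middle ball, and $O(\Lambda^{s-2d-2})$ on the inner ball. The other terms therefore have size at least $c\Lambda^{-d}$ on the inner ball. This is a contradiction for large $\Lambda$.

By \eqref{three}, $L^2$-orthonormal bases of a finite-dimensional subspace of $\cH_d$ blow down to orthonormal harmonic polynomials of degree at most $d$ that vanish at the base point. This gives the dimension bounds.

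If every asymptotic cone is $\R^3/\pm1$ based at the vertex, put $d=2$. Otherwise put $d=1$. In both cases $\dim\cH_d\le2d+1$, and $\mu(\zeta)^d$ is single-valued near the base point of some cone.

Let $s_0,s_1$ be a suitable parallel basis of $S^+$, and put $D_if=df\cdot s_i$. Then $f$ is $I_\zeta$-holomorphic exactly when $(D_0+\zeta D_1)f=0$. Consecutive coefficients of $\mu(\zeta)^d$ give $2d+2$ independent solutions $(f,h)$ of the flat Dirac equation $D_0f+D_1h=0$. Approximate them by harmonic pairs on large balls of $X$, using \cite{AH}. By \eqref{br}, the error in the Dirac equation tends to zero in $L^2$. Remove this error by solving the Dirichlet problem for $DD^*=\nabla^*\nabla$ on $S^-$. The correction is small, by the Kato and Poincar\'e inequalities.

Subtract the values at $o$. Every element of the resulting space satisfies the hypothesis of \eqref{three}, with $s=d+\frac12$, at the top scale. So it does at all scales down to $k_0$. Orthonormalize on $B(o,R_{k_0})$ and pass to a limit. This gives $2d+2$ independent solutions with components in $\cH_d\otimes\C$. Hence
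\[
\dim_\C(D_0\cH_d+D_1\cH_d)\le2\dim\cH_d-2d-2 .
\]
So the equation $(D_0+\zeta D_1)z(\zeta)=0$, for $z$ of degree at most $2d$ with coefficients in $\cH_d\otimes\C$, has more unknowns than equations. A nonzero solution blows down to a multiple of $\mu(\zeta)^d$, since invariant $I_\zeta$-holomorphic polynomials are polynomials in $\mu(\zeta)$. Hence the solution is unique up to scale, and we may take it real. It is a proper map.

If $d=1$, the regular fibres of this moment map are compact. Then the Killing field is periodic, and Theorem \ref{BS} applies. If $d=2$, the sign of the blow-down is constant by continuity, and we make it positive.
\end{proof}

From now on $X$ is not of the form $A(c,S)$. Put $\rho=|z|^{1/2}$ and $r=d(o,\cdot)$. Lemma \ref{mult} gives $\rho\ge r^\epsilon$ and $|\nabla z|\le C\rho^2/r$ at infinity. It also shows that
\begin{equation}\label{nosq}
\text{no $z(\zeta)$ is the square of a holomorphic function,}
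\end{equation}
because $\mu(\zeta)^2$ has no continuous square root on $\R^3/\pm1$.

For $z\notin Q$, let $\mathbf e$ be a unit eigenvector for the lowest eigenvalue of $M_z$. Identify $\zeta\in\PP$ with a unit vector $\hat\zeta$, so that $\{p:p(\zeta)=\eta\}$ is a line parallel to $\hat\zeta$. The roots of $z$ lie two in each open hemisphere about $\pm\mathbf e$. Direct substitution shows that the integral of $d\zeta/\sqrt z$ over the equator is $\pm2K(z)$. The roots are distinct exactly when $z\notin\pm Q$. In that case the form $\varpi=d\zeta/\eta$ on the elliptic curve $C_z=\{\eta^2=z(\zeta)\}\subset\cO(2)$ has period lattice
\begin{equation}\label{lattice}
2K(z)\Z+2iK(-z)\Z .
\end{equation}
A contour integral of $I_\zeta$-holomorphic functions is harmonic. So for constant $z_0$, the functions $K(\pm(z-z_0))$ on $X$ are harmonic where they are finite. They are continuous with values in $(0,\infty]$, so each is superharmonic or identically infinite. At infinity $K(-z)\asymp1/\rho$, and comparison with the Green function gives
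\begin{equation}\label{growth}
\rho\le C\varphi(r)\le Cr^2 .
\end{equation}
We write $O(\rho^{-\infty})$ for a quantity that is $O(\rho^{-N})$ for every $N$.

\begin{lem}\label{decay}
After subtracting a constant from $z$, we have $z=\mu^2+z^\perp$ near infinity, where $\mu$ is smooth up to sign and $|z^\perp|+|\nabla z^\perp|=O(\rho^{-\infty})$.
\end{lem}
\begin{proof}
Let $R_j\to\infty$, and let $z_j=o(R_j^2)$ be constants. Put $\tilde z_j=(z-z_j)/R_j^2$, and let $E_j$ be its largest distance from $Q$ on $\{R_j/4\le\rho\le4R_j\}$. By projection to the nearest point, write $\tilde z_j=\mu_j^2+E_jn_j$.

Locally, rotate so that $\zeta=0$ is away from the roots, and expand $\sqrt{\tilde z_j}=\sum\eta_k\zeta^k$. The $\eta_k$ are harmonic, and $\eta_3,\eta_4$ are defining functions for the squares among complex quartics. So $n_j$ is a smooth function of $\tilde z_j$ and of the bounded harmonic functions $\eta_3/E_j$ and $\eta_4/E_j$. Thus it is uniformly Lipschitz in the interior, and Proposition \ref{cones}(2) applies to it.

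Let $\zeta_j(x)$ be the root of $\mu_j(x)$ in the direction of $\mu_j(x)$. Put $s_j=n_j(\zeta_j)=\tilde z_j(\zeta_j)/E_j$. Then
\[
ds_j=E_j^{-1}(d\tilde z_j)(\zeta_j)+n_j'(\zeta_j)\,d\zeta_j .
\]
The first term has type $(1,0)$ for $I_{\zeta_j}$. In the limit $d\zeta_j$ has this type too, so the limit $s$ has $ds$ proportional to $d\zeta$. Therefore $s$ is a holomorphic function of the direction of $\mu$. It is then a section of $\cO(4)$, that is, a real quartic $z_*$. Now $n_j-z_*$ is $o(1)$ at the roots of $\mu_j$, so it is within $o(1)$ of the tangent space $\mu_j\R^3$ of $Q$. Hence
\begin{equation}\label{improve}
\operatorname{dist}(\tilde z_j-E_jz_*,Q)=o(E_j)\quad\text{on }\{R_j/2\le\rho\le2R_j\}.
\end{equation}

Let $e_k$ be the minimum, over constants $z_0$ with $|z_0|\le\delta4^k$, of the largest distance of $z-z_0$ from $Q$ on $\{2^{k-1}\le\rho\le2^{k+1}\}$. Here $\delta$ is small and fixed, and $e_k=o(4^k)$. The normal spaces of $Q$ span $\R^5$. So the minimizers are $o(4^k)$, and consecutive ones differ by $O(e_k+e_{k+1})$. Now \eqref{improve} gives $e_k\le o(1)(e_{k-1}+e_{k+1})$. By iteration, $e_k$ decays faster than any exponential, and the minimizers converge equally fast. Subtract their limit. The gradient estimate for $\eta_3,\eta_4$ bounds $\nabla z^\perp$.
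\end{proof}

Define real vector fields by $\iota_\xi\Omega(\zeta)=dz(\zeta)$ and $\xi_\eta=\xi/2\eta$, where $\eta^2=z(\zeta)$ and complex scalars act through $I_\zeta$. By Lemma \ref{decay}, the $(0,1)$-part of $d\mu(\zeta)$ is $O(\rho^{-\infty})$ for $\zeta$ away from the roots of $\mu$, and hence for all $\zeta$. So there is a vector field $\kappa$, defined up to sign, with $d\mu_a=\iota_\kappa\omega_a+O(\rho^{-\infty})$. Wherever $|\eta|$ is bounded below by a fixed power of $1/\rho$, a suitable choice of sign gives
\begin{equation}\label{far}
\mu(\zeta)=\eta+O(\rho^{-\infty}),\qquad\xi_\eta=\kappa+O(\rho^{-\infty}),\qquad d\mu(\xi_\eta)=O(\rho^{-\infty}).
\end{equation}
Let $Z=X\times\PP$ be the twistor space, and let $\mathrm{Crit}\subset Z$ be the analytic set $\{\xi=0\}$.

\begin{lem}\label{period}
The field $\xi$ generates an action of $\C$, and $\dim_\C\mathrm{Crit}\le1$. After multiplying $z$ by a positive constant, every nonconstant orbit of $\xi_\eta$ has period lattice $2\pi\Z$, and every nonconstant orbit of $\xi$ in $\{z(\zeta)=0\}$ is free.
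\end{lem}
\begin{proof}
By Lemma \ref{decay} and \eqref{growth}, $|\xi|\le C(1+|z(\zeta)|^{1/2})(1+r)$. Since $z(\zeta)$ is constant along orbits, the action is complete. Off $\mathrm{Crit}$, orbits are open in the fibres of $z(\zeta)$. So every period continues holomorphically to nearby points of $Z$, and nonzero periods are locally bounded below.

At a point of $X$ we can write
\begin{equation}\label{pencil}
dz(\zeta)(w)=\psi_0(\zeta)w^0(\zeta)+\psi_1(\zeta)w^1(\zeta).
\end{equation}
Here the $\psi_i$ are cubics, and $w\mapsto(w^0,w^1)$ identifies $T_xX\otimes\C$ with pairs of linear forms. The common zeros of $\psi_0,\psi_1$ are the points of $\mathrm{Crit}$, and they come in antipodal pairs. If there are none, $dz$ is injective. Otherwise $dz=0$, or $dz$ has image $q\R^3$ for a real quadratic $q$ and $\xi=q(\zeta)w$ for a vector $w\in\ker dz$.

Suppose $\mathrm{Crit}$ contains a complex surface. Then $dz$ has rank at most $3$ on an open set, and so everywhere. Generic fibres of $z$ are unions of circles, along which $q$ is constant up to scale. The time around such a circle is $1/q_*(\zeta)$ for a real quadratic $q_*$. This time is a period, so $q_*$ is locally a multiplet. It is nonconstant, since no $z(\zeta)$ is constant. Its Killing field is tangent to the circles, and it extends to the simply connected analytic manifold $X$. Then Theorem \ref{BS} applies, which we have excluded. So $\dim\mathrm{Crit}\le1$, and $dz$ generically has rank four.

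No orbit is a torus, by Lemma \ref{iso}. Put $\Pi=\tau^{-2}$ if the period lattice of $\xi$ is $\tau\Z\neq0$, and $\Pi=0$ if it is trivial. This is a continuous section of $\cO(4)$ on $Z\setminus\mathrm{Crit}$, holomorphic where it is nonzero. By the theorems of Rad\'o and Hartogs it is holomorphic on $Z$, so it is a quartic multiplet. It is constant on orbits, so $d\Pi(\zeta)=\lambda\,dz(\zeta)$ with $\lambda$ holomorphic on $Z\setminus\mathrm{Crit}$. Such a function is constant on generic twistor lines, hence constant. Thus $\Pi=\lambda z+z_0$.

By the proof of Proposition \ref{cones}, there are arbitrarily distant $o(1)$-thin points $x$, with $\mu(x)$ near any prescribed direction, at which $|\kappa|\ge c\rho/r$. Take $\zeta$ away from the roots of $\mu(x)$. At scale $\ell(x)$ the harmonic field $\xi_\eta$ is smoothly close to a multiple of the generator of the circle. So its orbit has a primitive period $T(\zeta)\approx\ell/|\kappa|$. The flow of $I_\zeta\xi_\eta$ changes $\mu\cdot\hat\zeta$ at a rate close to $|\kappa|^2$. So \eqref{far} shows that $T(\zeta)$ is real, and then that it is independent of $\zeta$, up to a relative error $O(\rho^{-\infty})$. But
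\[
4/T(\zeta)^2=\lambda+z_0(\zeta)/z(x)(\zeta).
\]
Varying the direction of $\mu(x)$ gives $z_0=0$ and $\lambda>0$. Now rescale $z$.
\end{proof}

With this normalization $z$ is canonical, by Lemma \ref{mult}. Let
\[
\hat Z=\{(x,\zeta,\eta):\eta^2=z(x)(\zeta)\ne0\}.
\]
The element $e^{-iw}\in\C^*$ acts on $\hat Z$ by the flow of $\xi_\eta$ for time $w$. Rotate a given $\zeta$ to $0$, and expand $\sqrt z=\eta+2h\zeta+\cdots$. Let $t$ be the mean of $h$ over the circle orbit.

\begin{lem}\label{nuts}
The function $t$ is real. Let $\bm\in\R^3$ be the point with $\bm(\zeta)=\eta$ and $\bm\cdot\hat\zeta=t$. Then $(\bm,\zeta)$ is a homeomorphism from $\hat Z/S^1$ onto $\{(p,\zeta):p(\zeta)\ne0\}$. There is a discrete closed set $S=-S$ in $\R^3\setminus0$ such that the fixed points are exactly the points with $\bm\in S$. They are nodes of their fibres.
\end{lem}
\begin{proof}
The first order term of $d\sqrt z\wedge\Omega(\zeta)=0$ says that $\bar\partial h=(\iota_{\xi_\eta}\omega_1)^{0,1}$. So the derivative of $t$ along $I_1\xi_\eta$ is the mean of $|\xi_\eta|^2$. At a fixed point the circle action is linearizable, effective and symplectic. Its weights are therefore $(1,-1)$, and the fibre has a node there. By Lemma \ref{decay} and \eqref{far},
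\begin{equation}\label{height}
t=\mu\cdot\hat\zeta+O(\rho^{-\infty}).
\end{equation}
Thus $\re t$ is proper on each fibre, locally uniformly in $(\zeta,\eta)$. Each component of a fibre is a chain of $\C^*$-orbits joined at nodes, along which $\re t$ increases from $-\infty$ to $\infty$. The imaginary part of $t$ is constant along the chain, so it vanishes by \eqref{height}.

The map $(\bm,\zeta)$ is now proper and locally injective, so it is a covering. Its target has fundamental group $\Z_2$, with double cover given by $\sqrt\eta$. By \eqref{nosq}, there is a loop along which $z(\zeta)$ has odd winding number. So $\hat Z$ is connected. This loop, traversed twice, lifts to a loop on which $\eta$ has odd winding number. Hence the covering is trivial.

A node moves holomorphically with $\zeta$, and its critical value satisfies $\eta'=2h=2t$. So $\bm$, viewed as a quadratic, agrees with $\eta(\zeta)$ to first order. Differentiate these two conditions at $\zeta=0$. The first gives $d\bm=e_1\,d\bm_1$. The second shows that the real form $d\bm_1$ has type $(1,0)$, so it vanishes. Thus $\bm$ is locally constant on the fixed set. That set is closed, and the description of it follows.
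\end{proof}

\section{Proof of Theorem \ref{main}: the equation.}

Let $p\in S$. Away from $\hat\zeta=\pm p/|p|$, the divisor $\{z(\zeta)=p(\zeta)^2\}\subset Z$ is identified with $\{\eta=p(\zeta)\}\subset\hat Z$. By Lemma \ref{nuts} it has two components,
\[
L_p^-=\{t\le p\cdot\hat\zeta\},\qquad L_p^+=\{t\ge p\cdot\hat\zeta\}.
\]
Their closures in $Z$ are analytic, by the Remmert--Stein theorem. The real structure exchanges them, and $L_{-p}^-=L_p^+$ in $Z$. For nonzero $p\notin S$ the divisor is irreducible.

We need one classical computation. If $p\notin\cE_z$, then the lowest eigenvalue of $M_z-pp^t$ is simple, and it has a unit eigenvector $\mathbf e$ with $\mathbf e\cdot p>0$. Call the two roots of $z-p^2$ in the hemisphere about $\mathbf e$ \emph{outward}, and the other two \emph{inward}. Lift them to $C_z$ by $\eta=p(\zeta)$. Let $\iota(\zeta,\eta)=(\zeta,-\eta)$.

\begin{lem}\label{abel}
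If $z\notin\pm Q$ and $\alpha_1,\alpha_2$ is the outward pair, then
\[
\re\int_{\iota\alpha_2}^{\alpha_1}\varpi\equiv U_z(p)\pmod{2K(z)}.
\]
The inward pair gives $-U_z(p)$.
\end{lem}
\begin{proof}
Take a branch point as the origin of $C_z$. The integral is $\alpha_1+\alpha_2$, and the four zeros of $\eta-p$ sum to zero. So the second claim follows from the first.

As a function of $p$, the integral is locally a sum of contour integrals of $\log(\eta-p(\zeta))\,\varpi$. So its real part is harmonic on the simply connected set $\R^3\setminus\cE_z$. For $p=Pe_1$ with $P$ large, the outward roots are $\zeta\approx\pm\sqrt{z(0)}/2P$, and the integral is asymptotic to $1/P$. The real part is invariant under rotations preserving $z$ and under $p\mapsto-p$. So its two boundary values at a point of the disc are equal. They are also opposite modulo $2K$, since outward and inward are exchanged across the disc. Hence the boundary value is constant. These properties characterize $U_z$.
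\end{proof}

We write $K$ for $K\circ z$. Put $X^\circ=\{z\notin\pm Q\}$. Since $dz$ has generic rank four, the complement of $X^\circ$ is polar, and so is each set $\{z-p^2\in\pm Q\}$.

\begin{lem}\label{Up}
For $p\in S$, let $\alpha_1,\alpha_2$ be the points at which the twistor line of $x\in X^\circ$ meets $L_p^-$. There is a positive superharmonic function $U_p=U_{-p}$ on $X$, harmonic on $X^\circ$, such that
\[
U_p\equiv\re\int_{\iota\alpha_2}^{\alpha_1}\varpi\pmod{2K},\qquad U_p\in\{U_z(p),\,2K-U_z(p)\},\qquad\inf U_p=0 .
\]
On a large ball about $o$ where $\rho\le R$, the pair is outward for every $|p|\ge CR$.
\end{lem}
\begin{proof}
Let $x\to\infty$ with $\mu(x)$ in a fixed direction not parallel to $p$. The roots of $z-p^2$ are close to the directions $\pm(p-\mu)$ and $\pm(p+\mu)$. By \eqref{height}, those on $L_p^-$ are the directions of $p-\mu$ and $p+\mu$. The eigenvector $\mathbf e$ bisects these two, so the pair is outward.

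On the connected set $\{z-p^2\notin Q\}$ no root crosses the equator orthogonal to $\mathbf e$. So $\alpha_1$ and $\alpha_2$ always lie in one hemisphere. Put $U_p=U_z(p)$ where they are outward, and $U_p=2K-U_z(p)$ where they are inward. Both expressions equal $K$ when $p\in\cE_z$. By Lemma \ref{abel}, $U_p$ is the stated integral. It is continuous on $X^\circ$. Off a polar set it is given by contour integrals of $\log(\sqrt z-p)/\sqrt z$. So it is harmonic on $X^\circ$. Being positive, it extends superharmonically to $X$. It tends to zero along the points considered first.

For the last claim, fix two points of $X$ whose quartics have no common root. For one of them, $|\eta|$ is bounded below at the roots of $z-p^2$, and so $t$ is bounded there, uniformly for large $p$. Its pair is therefore outward. On the ball we have $p\notin\cE_z$, so the pair remains outward.
\end{proof}

\begin{lem}\label{sections}
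The map $z:Z\to\cO(4)$ has local holomorphic sections near every point of $\cO(4)$. Any two are related by $\sigma'=f\cdot\sigma$, where $f(\zeta,\eta)$ is meromorphic, including along $\eta=0$, and $f(\zeta,\eta)f(\zeta,-\eta)=1$. The divisor of $f$ consists of the pieces of the curves $\{\eta=p(\zeta)\}$, $p\in S$, over which $\sigma$ and $\sigma'$ lie in different components $L_p^\pm$. The set $S$ does not accumulate at $0$. It is finite if and only if $b_2(X)<\infty$.
\end{lem}
\begin{proof}
Fibres over $z\ne0$ have smooth points by Lemma \ref{nuts}. Near a generic point of a component of the zero fibre, write $z(\zeta)=u^k$ and $\Omega=du\wedge dw$. The flow of $\xi$ for the period $\pi/\eta$ changes $w$ by a nonzero multiple of $u^{k/2-1}$. If $k>2$ the orbit cannot close up in this time. So $k\le2$. If no component were reduced, $z(\zeta)$ would be a square, contrary to \eqref{nosq}. Thus local sections exist.

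For $\eta\ne0$, locally only finitely many nodes lie between $\sigma$ and $\sigma'$. Each has the local model $uw=\eta-p(\zeta)$, with $\C^*$ acting by weights $(1,-1)$. So $f$ is meromorphic there. It has a simple zero where $\sigma'\in L_p^-$ and $\sigma\in L_p^+$, and a simple pole in the opposite case.

Fix $\zeta$. If $\sigma$ and $\sigma'$ lie in one orbit at $z=0$, then $f$ is holomorphic at $\eta=0$, with value $1$. If they do not, then for small $\eta$ the function $f$ omits the three values $1,e^\eta,e^{2\eta}$. Picard's theorem, applied to the cross ratio, shows that $f$ is meromorphic at $\eta=0$. Levi's extension theorem now gives meromorphy in both variables. The symmetry of $f$ gives $f(\zeta,0)=\pm1$. The value $1$ implies that the orbits agree, since $\eta^{-1}\log f$ is then holomorphic. So a zero fibre has at most two nonconstant orbits.

Cover the zero section of $\cO(4)$ by the domains of finitely many local sections and their real conjugates, and shrink these domains slightly. Only finitely many $p$ occur in the divisors of the transition functions. If $p\in S$ were small enough, all the sections would therefore lie in the same component $L_p^\pm$ along the connected curve $z=p^2$. This is impossible, because conjugation exchanges the components.

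Finally take $\zeta$ generic. Its zero fibre is reduced, so it has finite topological type. By Lemma \ref{nuts}, its complement is a circle fibration over $(\R^3\setminus\R\hat\zeta)/\pm1$, with one collapsed circle for each pair $\pm p\in S$. The statement about $b_2$ follows.
\end{proof}

In the rest of this section $S\ne\emptyset$, and $\sum'$ denotes a sum over pairs $\pm p$.

\begin{prop}\label{riesz}
There are $c\ge0$ and an integer $n\ge1$ with
\begin{equation}\label{rel}
c+\sum\nolimits'_{p\in S}U_p=nK\quad\text{on }X .
\end{equation}
In particular $\sum_{p\in S}1/|p|<\infty$.
\end{prop}
\begin{proof}
Take a large ball $B$ about $o$, and let $R=\sup_B\rho$. The curves $C_{z(x)}$, $x\in B$, lie in a disc bundle $W=\{|\eta|<CR\}\subset\cO(2)$. Cover $\overline W$ by the domains of finitely many sections $\sigma_\alpha$. By \eqref{height} we may assume that their values lie in a ball where $\rho\le CR$. Let $S_0=\{p\in S:|p|\le C_1R\}$. For large $C_1$, Lemma \ref{Up} shows that no $p\notin S_0$ occurs in the transition function between two sections with values in this ball.

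Let $g_\alpha(\zeta,\eta)$ be a holomorphic function whose divisor consists of the pieces of $\{\eta=p(\zeta)\}$, $p\in S_0$, over which $\sigma_\alpha\in L_p^-$. For $y=f\cdot\sigma_\alpha$ put $P_\alpha(y)=g_\alpha f$. By Lemma \ref{sections}, the quotients $P_\alpha/P_\beta$ are holomorphic units on open subsets of $W$. They define a line bundle $\mathcal L$ on $W$.

For generic $x\in B$, the twistor line extends locally to sections of $z$. So the $P_\alpha$ restrict to a holomorphic section $P$ of $\mathcal L$ on $C_{z(x)}$. Its zeros are the intersections with $L_p^-$, $p\in S_0$. If $S_0$ has $2k$ elements, there are $4k$ zeros. So $\mathcal L$ is smoothly isomorphic to $\cO(2k)$, with operator $\bar\partial+\beta$ for a smooth $(0,1)$-form $\beta$ on $W$. Abel's theorem, \eqref{lattice} and Lemma \ref{Up} give
\begin{equation}\label{AJ}
2\sum\nolimits'_{p\in S_0}U_p-2nK=\pm\re\frac1{2\pi i}\int_{C_z}\beta\wedge\varpi,\qquad n\in\Z .
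\end{equation}
By continuity this holds on the connected set $B\cap X^\circ$, with $n$ constant.

Only the $\iota$-odd part of $\beta$ contributes to the integral. As a density on $\PP$, the integrand is therefore bounded by $C(1+|z'/z|)$. So the right side of \eqref{AJ} is bounded, even when $C_z$ degenerates. Hence the left side extends harmonically to $B$. For $p\notin S_0$, the function $U_p=U_z(p)$ is bounded on $B$, hence harmonic there. Thus, as measures on $B$,
\[
\sum\nolimits'_{p\in S}\Delta U_p=n\,\Delta K .
\]
No $U_p$ is harmonic on all of $X$, so for large $B$ the integer $n$ is positive and independent of $B$. By the Riesz decomposition and Liouville's theorem, a positive superharmonic function on $X$ is the Green potential of minus its Laplacian, plus its infimum. Since $\inf U_p=0$, we obtain \eqref{rel} with $c=n\inf K$. At a fixed point of $X^\circ$ we have $U_p\asymp1/|p|$ for large $p$.
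\end{proof}

\begin{lem}\label{n}
We have $n\in\{1,2\}$. There are points of $X^\circ$ at which the pair is outward for every $p\in S$.
\end{lem}
\begin{proof}
Keep the notation of the last proof, with $R$ large. The set $S_0$ has $O(R)$ elements. So there is $\mu_0$ with $|\mu_0|\asymp R$, whose direction makes an angle at least $1/R$ with every element of $S_0$. By Lemma \ref{nuts} and \eqref{height}, the set $N=\{|\mu\mp\mu_0|<R^{-5}\}$ is nonempty, and we may assume $N\subset B$.

For $x\in N$ and $p\in S_0$, the lines through $p$ and $\pm\mu$ stay at distance at least $c/R$ from the origin. They make an angle at least $cR^{-2}$ with $\mu_0$. So \eqref{height} applies as in Lemma \ref{Up}, and all pairs are outward on $N$.

Let $D\subset\PP$ be the disc of radius $R^{-3}$ about the direction of $\mu_0$. For $x\in N\cap X^\circ$, the part of $C_z$ over $D$ is an annulus on which $P$ has no zeros. Trivialize $\mathcal L$ over $D$, and let $n'$ be the winding number of $P$ around this annulus.

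We claim that $n'=\pm n$. Cut $C_z$ along the core of the annulus, and let $\Theta$ be the $\iota$-odd primitive of $\re\varpi$. It jumps by $2K$ across the cut. Stokes' theorem gives \eqref{AJ} with $\Theta(\alpha_1)+\Theta(\alpha_2)$ in place of $U_p$ and $\pm n'$ in place of $n$. The points $\alpha_1$ and $\iota\alpha_2$ lie on the same sheet $\eta\approx\pm\mu(\zeta)$, at distance at least $cR^{-2}$ from the branch points. So $\Theta(\alpha_1)+\Theta(\alpha_2)=O(R^{-1}\log R)$. By \eqref{U}, the same bound holds for $U_z(p)$. On the other hand $K\gg R^{-1}\log R$ by Lemma \ref{decay}. So these two congruent numbers are equal, and the claim follows.

Choose $y_0=(\zeta_0,\eta_0)\in C_z$ over $\partial D$, and move $x$ once around its circle orbit for $y_0$. By \eqref{far} the orbit stays in $N$, if we start in the middle of $N$. A generic orbit also stays in $X^\circ$, whose complement is real analytic of codimension at least two. The quotient $P(y_0)/P(\iota y_0)$ winds $\pm2$ times. A path in the annulus from $\iota y_0$ to $y_0$ returns changed by an integer multiple of the core. Hence $n'$ divides $2$.
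\end{proof}

Let $\bx$ consist of one point from each pair $\pm p\in S$, together with $0$ if $n=1$. With $U_0=K$, equation \eqref{rel} becomes
\begin{equation}\label{final}
c+\sum_iU_{x_i}=2K .
\end{equation}

\begin{lem}\label{hyp}
Let $(c,\bx)$ be admissible, and put $F=c+\sum U_z(x_i)-2K$. Along $\Sigma(c,\bx)$ the differential $dF$, viewed as a traceless symmetric matrix, is invertible. Moreover $\Sigma(c,\bx)$ is a nonempty connected smooth hypersurface.
\end{lem}
\begin{proof}
Let $\lambda_i$ be the lower limit in \eqref{U} for $p=x_i$. Put $N(s)=\#\{i:\lambda_i<s\}$ and $d\sigma=\det(M_z+s)^{-1/2}ds$. The equation $F=0$ reads $\int_0^\infty(2-N)\,d\sigma=2c\ge0$. For a unit vector $e$ in the plane of $\cE_z$, adding a positive multiple of $ee^t$ to $M_z$ does not increase any $\lambda_i$. Therefore
\[
dF(ee^t)\ge\frac14\int_0^\infty(2-N(s))\;e^t(M_z+s)^{-1}e\;d\sigma>0 .
\]
The last inequality holds because $2-N$ is nonincreasing and changes sign, while the second factor is positive and strictly decreasing. A traceless matrix that is positive on a plane is invertible.

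The quantity $c/K+\sum U_z(x_i)/K$ increases strictly when $\cE_z$ is dilated, from at most $1$ to more than $2$. So $\{F=0\}$ is a radial graph over the connected set $S^4\setminus Q$. The walls $\{x_i\in\cE_z\}$ in it form a locally finite family. They are disjoint, since two points on the disc would already contribute $2K$. For $x_i\ne0$, the wall lies in the hypersurface where $x_i$ is in the plane of the disc. This hypersurface is connected, and it is one-sided, as one sees by turning the disc about $x_i$. So a path that crosses a wall can be rerouted alongside it, until either the wall ends or the path returns on the other side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume first that $X$ satisfies \eqref{star}, is not of the form $A(c,S)$, and that $\bx$ has at least three terms. Then $(c,\bx)$ is admissible. Let $X_0$ be the open set where $z\notin Q$, no nonzero $x_i$ lies on $\cE_z$, and all pairs are outward. It is nonempty by Lemma \ref{n}. By \eqref{final} it maps to $\Sigma(c,\bx)$, and it is closed in the preimage of $\Sigma(c,\bx)$. So $z:X_0\to\Sigma(c,\bx)$ is proper.

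This map is an immersion. If $dz$ had image $q\R^3$, then $q$ would lie in the kernel of the matrix $dF$. If $dz=0$ at $x$, then the twistor line of $x$ would consist of critical points, and Lemma \ref{nuts} would give $z(x)\in Q$. By Lemma \ref{hyp} the map is a covering. So $X$ is of type $D(c,\bx)$.

Now let $X'$ be complete and hyperk\"ahler with $b_2=\infty$, and let $X$ be its universal cover. Both have infinite energy by \cite{SZ}, so $X$ satisfies \eqref{star}. It remains to show that the deck group is trivial. It suffices to show that each deck transformation has a fixed point.

Suppose $X=A(c,S)$. Then $S$ is infinite. Since $1/|\mu|$ is superharmonic, the moment map spans $\cH_1$ modulo constants. So a deck transformation sends $\mu$ to $\pm\mu+b$. With the plus sign we have $b=0$, because a periodic $S$ is not summable, and then the points over $S$ are fixed. With the minus sign, the fibre over $b/2$ is a point or a reflected circle, so it contains a fixed point.

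Otherwise deck transformations preserve the canonical proper map $z$, and so form a finite group. Then $b_2(X)=\infty$, and $S$ is infinite by Lemma \ref{sections}. For $p\in S$ and generic $\zeta$, the fibre $\{z(\zeta)=p(\zeta)^2\}$ has exactly one node. Every deck transformation fixes it.
\end{proof}

\section{Proof of Theorem \ref{moduli}.}

We first recover the complex structures from the hypersurface. Let $N$ be an invertible traceless symmetric matrix, viewed as a linear form on quartics. Let $\Psi$ be the space of cubics $\psi$ with $N(\psi l)=0$ for all linear forms $l$. It has dimension two, because a larger dimension would make $N$ a multiple of evaluation at a point, which is not real. It has no common zero. Indeed, by reality a common zero would give a common real quadratic factor $q$, and then $Nq=0$. So multiplication identifies $\Psi\otimes\{\text{linear forms}\}$ with $\ker N\otimes\C$.

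Take $N=dF$. Comparison with \eqref{pencil} shows that
\begin{equation}\label{T01}
T^{0,1}_{I_\zeta}=\Psi\cdot\{l:\ l(\zeta)=0\}.
\end{equation}
Thus $\Sigma(c,\bx)$ determines all the $I_\zeta$. They determine the Levi-Civita connection, which is their Obata connection, and they determine the conformal class. So they determine the metric up to a constant factor.

\begin{proof}[Proof of uniqueness]
Two manifolds of type $D(c,\bx)$ are locally homothetic, by a triholomorphic map that commutes with $z$. If both are complete and simply connected, this map extends globally by analyticity. The period $2\pi$ forces it to be an isometry.
\end{proof}

For existence we start from the ALF-$D_k$ spaces.

\begin{thm}[Cherkis--Kapustin \cite{CK}, Cherkis--Hitchin \cite{CH}; see also \cite{CC}]\label{CK}
Let $k\ge4$, $t>0$, and let $x_1,\dots,x_k\in\R^3$ be generic. There is a complete simply connected ALF-$D_k$ space with a real quartic multiplet $z=\eta^2$ of quadratic growth, whose twistor space is described as follows. It is obtained from the equation
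\[
P(\eta)P(-\eta)=\prod_i\big(x_i(\zeta)^2-\eta^2\big),\qquad P=\prod_ix_i(\zeta)+u\eta+w\eta^2,
\]
in the variables $(u,w,z)$, by cancelling a factor $z$ and resolving singularities. The symplectic form is a constant multiple of $d\eta\wedge d\log P$. Up to a universal constant in the exponent, $P$ takes values in $\cO(2k)$ twisted by the transition function $e^{t\eta/\zeta}$.
\end{thm}

These spaces satisfy \eqref{star}, so Section 4 applies to them. Normalize the metric so that the period is $2\pi$. For generic $\zeta$ the critical points of $z(\zeta)$ are $k$ nodes, with values $x_i(\zeta)^2$. So $S=\{\pm x_i\}$. On $\eta=0$ the section $P$ depends only on $\zeta$, which makes the winding number $n$ even. So $n=2$. The right side of \eqref{AJ} is the residue of $(t\eta/\zeta)\varpi$, up to a universal factor, and this is a constant multiple of $t$. Thus every $c>0$ occurs, and types $D(c,\bx)$ exist for generic finite $\bx$.

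\begin{proof}[Proof of existence]
Let $(c,\bx)$ be admissible and infinite. Take spaces $X_k$ as above, of type $D(c+1/k,(x^k_1,\dots,x^k_k))$, where $\sum_{i\le k}|x_i^k-x_i|\to0$. Near a point of $\Sigma(c,\bx)$ their hypersurfaces converge smoothly. By Lemma \ref{hyp} and \eqref{T01}, their metrics converge smoothly there after multiplication by suitable constants. Choose base points in this region. By \cite{ChN}, a subsequence converges to a complete hyperk\"ahler orbifold $X_\infty$, smoothly away from isolated points.

\emph{The quartics converge.} Always $U_p\ge U_z(p)$. Formula \eqref{U} gives
\[
aK(z)\ge\log(4a/b),\qquad a\big(K(z)-U_z(p)\big)\le\operatorname{arcsinh}(|p|/b).
\]
So \eqref{final} implies, for $3\le j\le k$,
\[
(j-2)\log(4a/b)\le\sum_{i\le j}\operatorname{arcsinh}(|x_i^k|/b).
\]
This bounds $b$, and then gives
\begin{equation}\label{thin}
b^2\le C_j\,a^{2-j},
\end{equation}
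uniformly in $k\geq j$. In particular $K(-z_k)\le C/|z_k|^{1/2}$ where $|z_k|$ is large. The positive superharmonic functions $K(-z_k)$ are locally bounded below, by the weak Harnack inequality. So the $z_k$ are locally bounded, and a subsequence converges to a multiplet $z$. It has generic rank four and satisfies \eqref{thin} for every $j$.

\emph{The limit is smooth.} Suppose it has a singular point with group $\Gamma$. The corresponding region $N_k\subset X_k$ is diffeomorphic to the minimal resolution of $\C^2/\Gamma$ \cite{Ba,Kr}, so $\chi(N_k)\ge2$. For generic $\zeta$, the lift of $z(\zeta)$ to $\C^2$ has an isolated critical point, with Milnor number $m\ge1$. By the Poincar\'e--Hopf theorem, $z_k(\zeta)$ has
\[
\chi(N_k)+(m-1)/|\Gamma|\ge2
\]
nodes in $N_k$. At the node for $p$, the divisors $L_p^\pm$ meet, and this forces $p\in\cE_z$. So only boundedly many indices occur. Two of the critical values converge to the same limit. Hence $x_i(\zeta)^2=x_j(\zeta)^2$ for some $i\neq j$, which is false for generic $\zeta$.

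\emph{The limit is dihedral.} Let $X$ be the universal cover of $X_\infty$. Since $K(-z)$ is a nonconstant positive superharmonic function, $X$ is nonparabolic, and $|z|^{1/2}\le C/G(o,\cdot)$ at infinity.

Suppose $X$ has Euclidean volume growth. Then it is $\R^4$ or one of Kronheimer's quotients \cite{ChN,Kr}. Each $z(\zeta)$ has polynomial growth, so it is a regular function. Hence $z(X)$ is an unbounded semialgebraic set. By \eqref{thin}, it lies in $Q$ outside a compact set. This contradicts rank four. So \eqref{star} holds.

If $X$ were a Gibbons--Hawking space, then by Lemma \ref{mult} the space $\cH_2$ would consist of polynomials in its moment map. This again contradicts rank four. So $z$ is a multiple of the canonical quartic of $X$, plus a constant. By \eqref{thin} and Lemma \ref{decay}, the constant is zero and the multiple is positive. Rescale the metric so that $z$ is the canonical quartic.

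\emph{The limit has the given parameters.} Nodes persist in $X_k$, so the set $S$ of $X$ is contained in $\{\pm x_i\}$. Conversely let $p=x_i\ne0$. The divisors $L^\pm_{x_i^k}$ converge to two conjugate divisors whose sum is $\{z=p^2\}$. So this divisor is reducible, and $p\in S$.

The component $L_p^-$ is the one along which the flow of $I_\zeta\xi_\eta$ approaches the node. This property passes to the limit. Hence so do the functions $U_{x_i}$; when $x_i=0$ the limit is $K$. The tails of the sums are locally uniformly small. So $X$ satisfies \eqref{final} with the given $(c,\bx)$. Since $K$ is nonconstant, comparison with \eqref{rel} shows that these are the parameters attached to $X$ in Section 4.

Thus $X$ is of type $D(c,\bx)$, and $b_2(X)=\infty$ by Lemma \ref{sections}. Finally $z$, $S$, $n$ and $c$ were all constructed canonically from $X$. So $X$ determines $c$ and $\{\pm x_i\}$.
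\end{proof}

\end{document}
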